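\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[left=25mm,right=25mm,top=25mm,bottom=35mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\calC}{\mathscr{C}}
\newcommand{\calD}{\mathscr{D}}
\newcommand{\calG}{\mathscr{G}}
\newcommand{\calN}{\mathscr{N}}
\newcommand{\calV}{\mathscr{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tD}{\widetilde{\Delta}}
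\DeclareMathOperator{\dv}{div}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\size}[1]{[\![#1]\!]}

\begin{document}
\begin{center}
{\huge Global solutions of the surface quasi-geostrophic\\[2mm] equation with space-time white noise}
\vspace{8mm}
\hrule
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We prove that the surface quasi-geostrophic equation on the two-dimensional torus, with dissipation $(-\Delta)^{\alpha/2}$ and additive space-time white noise, is globally well posed and exponentially mixing for every $\alpha\in(4/3,2]$. This is the whole subcritical range, in which the unique solution was so far only known to exist for a short time. More generally, we obtain global solutions and invariant measures for homogeneous Gaussian noise, white in time, whenever the linear solution has regularity better than $-\min\{1/2,\alpha-1\}$. We subtract an ansatz that transports the forcing along the flows of the truncated drift. The remainder then satisfies a dissipative estimate in $L^p$ for large $p$.
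\vspace{5mm}
\hrule
\vspace{8mm}

\section{Introduction}

We consider the dissipative surface quasi-geostrophic (SQG) equation with additive noise,
\begin{equation}\label{eq:sqg}
\partial_t\theta+\Lambda^\alpha\theta+u\cdot\nabla\theta=\xi,\qquad u=R^\perp\theta:=\nabla^\perp\Lambda^{-1}\theta,\qquad\theta(0)=\theta_0,
\end{equation}
on the torus $\T^2$. Here $\Lambda=(-\Delta)^{1/2}$ and $\alpha\in(1,2]$, and $\xi$ is white in time and so rough in space that $\theta(t)$ is only a distribution. The main example is space-time white noise.

For regular forcing the equation is well understood. The drift is divergence free, so the $L^p$ norms of $\theta$ stay bounded, and for $\alpha>1$ and large $p$ this prevents blow-up. See \cite{Res95,CW99} for the deterministic equation and \cite{RZZ15} for regular noise.

With space-time white noise, $\theta(t)$ has regularity just below $\alpha/2-1$ and all its $L^p$ norms are infinite. The scaling $\theta\mapsto\lambda^{\alpha-1}\theta(\lambda^\alpha t,\lambda x)$ shows that the critical regularity is $1-\alpha$, so the equation is subcritical exactly if $\alpha>4/3$. In this range Forstner and Saal \cite{FS21} constructed local solutions with regularity structures. For $\alpha<3/2$, Hofmanov\'a, Luo, Zhu and Zhu \cite{HLZZ24} constructed infinitely many global solutions by convex integration, see also \cite{HZZ23}. Their regularity is around $-1/2$, which lies outside the class where uniqueness holds. To our knowledge it has remained open whether the unique local solution can explode.

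The known routes to global bounds do not apply directly. The argument of Da Prato and Debussche \cite{DPD02} needs an explicit invariant measure, and the two quadratic invariants of SQG only provide one for noises that are not subcritical. Arguments based on the maximum principle, such as \cite{ZZZ22,SS26}, concern equations of KPZ type; see also \cite{Ji26} for a priori estimates for fractional Burgers equations. The closest results are those of Hairer and Rosati \cite{HR24} and of Hairer and Zhao \cite{HZ24} on the two-dimensional Navier--Stokes equations. They use $L^2$ estimates and a frequency cutoff that grows with the solution. Both works need the linear solution to be no rougher than a log-correlated field, and the time-uniform bounds of \cite{HZ24} also need the noise to be weak at high frequencies. For \eqref{eq:sqg} with $\alpha<2$ there are two further obstacles: the solution is rougher by a positive power, and the $L^2$ norm is supercritical, so that even a perfect energy estimate would not exclude blow-up.

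Here we show that there is no explosion. Suppose that the linear equation has a solution of regularity just below $-\kappa$, where $\kappa<\min\{1/2,\alpha-1\}$. Then \eqref{eq:sqg} has a unique global solution, with moment bounds that are uniform in time, and it has an invariant measure (Theorem~\ref{thm:main}). For $\alpha\leqslant3/2$ this is every subcritical value of $\kappa$. For space-time white noise it covers all $\alpha\in(4/3,2]$, at any intensity, and we also prove exponential mixing (Corollary~\ref{cor:white}).

A related linear problem appears in the work of Kremp and Perkowski \cite{KP22}. Up to time reversal, the operator in \eqref{eq:sqg} is the Kolmogorov operator of an $\alpha$-stable process with distributional drift. Building on \cite{DD16,CC18}, they solve such equations with a paracontrolled ansatz \cite{GIP15}, which moves the singular interaction with the drift into an explicit term and leaves a more regular remainder. In their setting the drift is given, and the bounds are allowed to grow with its norm. In \eqref{eq:sqg} the drift is the unknown, so we need an ansatz whose size does not depend on the drift at all. We get it by transporting the $j$-th Littlewood--Paley block of the forcing along the flow of the frequencies of $u$ below $2^j$, and applying the stable semigroup only afterwards. Along each flow line the noise is a Brownian motion whose variance does not depend on $u$. The price is a commutator, but this only contains \emph{increments} of the velocity. The Dirichlet form of the stable process controls such increments with the weight that is needed for an $L^p$ estimate.

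Several ingredients are taken from elsewhere. The cancellation that gives a meaning to the nonlinearity goes back to Resnick \cite{Res95} and Marchand \cite{Mar08}. Stochastic objects that depend on the solution are central in the work of Bringmann and Cao \cite{BC24} on the Abelian Higgs model. Our commutator is of DiPerna--Lions type \cite{DL89}, and the pointwise use of the nonlocal dissipation against Riesz transforms is in the spirit of Constantin and Vicol \cite{CV12}. The auxiliary damping is the device of Crauel and Flandoli \cite{CF94}, and our Lyapunov function is an $L^p$ version of the one in \cite{HZ24}.

\paragraph{Structure of the paper} Section~\ref{sec:pre} contains the notation, the local theory and two estimates for the dissipation. In Section~\ref{sec:ansatz} we introduce the transported ansatz and derive the a priori bound. Section~\ref{sec:global} gives the main theorem on global solutions, and Section~\ref{sec:white} treats the ergodicity of the equation with white noise. Two elementary proofs are deferred to the appendix.

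\section{Preliminaries}\label{sec:pre}

We equip $\T^2=(\R/2\pi\Z)^2$ with the normalized Lebesgue measure and identify functions on $\T^2$ with periodic functions on $\R^2$. Solutions, initial conditions and forcings have spatial mean zero.

Fix a smooth radial function $\varrho$, supported in $\{1/2\leqslant\abs{k}\leqslant2\}$, with $\sum_{j\in\Z}\varrho(2^{-j}k)=1$ for $k\neq0$. Let $\Delta_j=\varrho(2^{-j}D)$, which vanishes on periodic functions if $j<0$, and set
\[
S_j=\sum_{i<j}\Delta_i,\qquad\tD_j=\Delta_{j-1}+\Delta_j+\Delta_{j+1},\qquad\wt{x}_j=1+2^j\abs{x}.
\]
For $a\in\R$ we write $\norm{f}_a=\sup_{j\geqslant0}2^{ja}\norm{\Delta_jf}_{L^\infty}$, and $\calC^a$ is the closure of the smooth mean zero functions under this norm. By Bernstein's inequality, $\norm{f}_{-2/p}\lesssim\norm{f}_{L^p}$. We refer to \cite{BCD11} for background.

Let $P_t=e^{-t\Lambda^\alpha}$, and let the symbol $m$ be smooth away from $0$ and homogeneous of degree $b$. By scaling and integration by parts, $m(D)P_t\Delta_j$ is the convolution with a kernel $K$ on $\R^2$ that satisfies
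\begin{equation}\label{eq:kernel}
\int_{\R^2}K=0,\qquad\abs{K(x)}\lesssim2^{jb}e^{-c2^{j\alpha}t}\,2^{2j}\wt{x}_j^{-20}.
\end{equation}
In particular we have the Schauder estimate
\begin{equation}\label{eq:schauder}
\norm{P_tf}_{a+b}\lesssim t^{-b/\alpha}\norm{f}_a,\qquad b\geqslant0.
\end{equation}

We write the nonlinearity as $u\cdot\nabla\theta=B(\theta,\theta)$, where
\[
B(f,g)=\tfrac12\dv\big(fR^\perp g+gR^\perp f\big).
\]
Since the kernel of $R^\perp$ is odd, the resonant part of $B$ is better than that of a general product. The following lemma is proved in Appendix~\ref{app:B}.

\begin{lemma}\label{lem:B}
Let $\sigma\in(0,1/2)$. Then
\begin{align}
\norm{B(f,g)}_{a-1-\sigma}&\lesssim\norm{f}_{-\sigma}\norm{g}_a+\norm{f}_a\norm{g}_{-\sigma},&&a\geqslant-\sigma,\label{eq:B1}\\
\norm{B(f,g)}_{-1-\sigma}&\lesssim\norm{f}_{-\sigma}\norm{g}_a,&&a>0.\label{eq:B2}
\end{align}
In particular, $B$ extends to a bounded bilinear map from $\calC^{-\sigma}\times\calC^{-\sigma}$ to $\calC^{-1-2\sigma}$.
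\end{lemma}

\begin{assumption}\label{ass}
Let $(\beta_k)_{k\in\Z^2\setminus\{0\}}$ be complex Brownian motions with $\E\abs{\beta_k(t)}^2=t$, independent up to the constraint $\beta_{-k}=\overline{\beta_k}$. The noise is $\xi=\partial_tW$, where
\[
W_t(x)=\sum_{k\neq0}\lambda_k\beta_k(t)e^{ik\cdot x},\qquad\lambda_k=\lambda_{-k}\in\R,\qquad\abs{\lambda_k}\lesssim\abs{k}^{\kappa+\alpha/2-1},
\]
and $0\leqslant\kappa<\min\{1/2,\alpha-1\}$.
\end{assumption}

Space-time white noise with its zero mode removed corresponds to constant $\lambda_k$ and $\kappa=1-\alpha/2$. Let $W^n$ be the part of $W$ with $\abs{k}\leqslant n$. We set $X_t=\int_0^tP_{t-r}\,dW_r$ and define $X^n$ in the same way from $W^n$. A direct computation gives
\[
\E\abs{\Delta_j(X_t-X_r)(x)}^2\lesssim2^{2j\kappa}\big(1\wedge2^{j\alpha}\abs{t-r}\big).
\]
By the Besov embedding and Kolmogorov's criterion, $X$ is therefore a centered Gaussian variable in $C([0,T],\calC^{-\sigma})$ for all $\sigma>\kappa$, and $X^n\to X$ in probability in that space.

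\begin{definition}\textbf{(Solution)}\label{def:sol}\\
Let $0<\sigma<\min\{1/2,\alpha-1\}$. A function $\theta\in C([0,T],\calC^{-\sigma})$ solves \eqref{eq:sqg} if
\begin{equation}\label{eq:mild}
\theta(t)=P_t\theta_0-\int_0^tP_{t-r}B(\theta(r),\theta(r))\,dr+X_t,\qquad t\in[0,T].
\end{equation}
\end{definition}

\begin{proposition}\label{prop:local}
Let $0<\sigma<\min\{1/2,\alpha-1\}$, $\theta_0\in\calC^{-\sigma}$ and $X\in C([0,\infty),\calC^{-\sigma})$ with $X_0=0$.
\begin{enumerate}
\item[(i)] Equation \eqref{eq:mild} has a unique maximal solution on an interval $[0,T^*)$. If $T^*<\infty$, then $\sup_{t<T^*}\norm{\theta(t)}_{-\sigma}=\infty$.
\item[(ii)] For all $R,T>0$ there are $\eta,C>0$ with the following property. Suppose that $\theta$ exists on $[0,T]$ and is bounded there by $R$ in $\calC^{-\sigma}$, and that
\[
d:=\norm{\theta_0-\theta_0'}_{-\sigma}+\sup_{t\leqslant T}\norm{X_t-X'_t}_{-\sigma}\leqslant\eta.
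\]
Then the solution $\theta'$ with data $(\theta_0',X')$ exists on $[0,T]$, and $\sup_{t\leqslant T}\norm{\theta(t)-\theta'(t)}_{-\sigma}\leqslant Cd$.
\item[(iii)] If $\theta_0$ is smooth and $X=X^n$, then $T^*=\infty$ and $\theta\in C([0,\infty),C^\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:schauder} and \eqref{eq:B1}, we have for $a\geqslant-\sigma$
\[
\norm{P_hB(f,g)}_a\lesssim h^{-(1+\sigma)/\alpha}\big(\norm{f}_{-\sigma}\norm{g}_a+\norm{f}_a\norm{g}_{-\sigma}\big),
\]
and the singularity at $h=0$ is integrable. With $a=-\sigma$, a Picard iteration gives (i), and Gronwall's inequality with a singular kernel gives (ii).

In case (iii), the same estimate bounds the Picard iterates in $\calC^a$, on a time interval whose length depends only on $a$ and on the norms in $\calC^{-\sigma}$. So $\theta$ is smooth in space before $T^*$. The function $w=\theta-X^n$ solves $(\partial_t+\Lambda^\alpha+u\cdot\nabla)w=-u\cdot\nabla X^n$. For an even integer $p\geqslant2/\sigma$ we test with $w^{p-1}$ and use that $R^\perp$ is bounded on $L^p$. This gives
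\[
\frac{d}{dt}\norm{w}_{L^p}\lesssim\norm{\nabla X^n}_{L^\infty}\big(\norm{w}_{L^p}+\norm{X^n}_{L^p}\big).
\]
Thus $\norm{\theta}_{-\sigma}$ is locally bounded in time, and $T^*=\infty$.
\end{proof}

Finally we describe what we need from the dissipation. Let $s\in(0,\alpha/2)$ and let $p$ be an even integer. For $v\in C^2(\T^2)$ we define
\[
\calG v(x)=\Big(\int_{\R^2}\frac{\abs{v(x+y)-v(x)}^2}{\abs{y}^{2+2s}}\,dy\Big)^{1/2},\qquad\calD(v)=\int_{\T^2}\abs{v}^{p-2}(\calG v)^2\,dx.
\]
The next lemma is a form of the Stroock--Varopoulos inequality, compare \cite{CC04,CTV15}. We include the proof in Appendix~\ref{app:D}.

\begin{lemma}\label{lem:D}
If $v\in C^2(\T^2)$ has mean zero, then $\norm{v}_{L^p}^p\lesssim\calD(v)\lesssim\langle v^{p-1},\Lambda^\alpha v\rangle$.
\end{lemma}

\begin{lemma}\label{lem:G}
Let $v\in C^2(\T^2)$, $j\geqslant0$ and $x,x'\in\R^2$. Then
\begin{equation}\label{eq:G1}
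\int_{\R^2}2^{2j}\wt{y}_j^{-5}\abs{v(x+y)-v(x)}\,dy\lesssim2^{-js}\calG v(x),
\end{equation}
and $V=R^\perp v$ satisfies
\begin{equation}\label{eq:G2}
\abs{\Delta_jV(x)}+2^{-j}\abs{\nabla S_jV(x)}\lesssim2^{-js}\wt{x-x'}_j^5\,\calG v(x').
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from the Cauchy--Schwarz inequality, because
\[
\int_{\R^2}2^{4j}\wt{y}_j^{-10}\abs{y}^{2+2s}\,dy\simeq2^{-2js}.
\]
For the second, let $K$ be the kernel of $R^\perp\Delta_j$. It has integral zero, so
\[
\Delta_jV(x)=\int K(x-z)\big(v(z)-v(x')\big)\,dz.
\]
By \eqref{eq:kernel} we have $\abs{K(x-z)}\lesssim\wt{x-x'}_j^5\,2^{2j}\wt{z-x'}_j^{-5}$, and \eqref{eq:G1} gives the bound for $\Delta_jV$. In the same way, $\abs{\nabla\Delta_iV(x)}\lesssim2^{i(1-s)}\wt{x-x'}_i^5\calG v(x')$. We sum this over $i<j$, using $s<1$.
\end{proof}

\section{The transported paracontrolled ansatz}\label{sec:ansatz}

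The aim of this section is an a priori bound for classical solutions that is uniform in the noise cutoff. We fix $\sigma$ with $\kappa<\sigma<\min\{1/2,\alpha-1\}$, and then $s$, $\eps>0$ and an even integer $p$ such that
\begin{equation}\label{eq:param}
1+\sigma<2s<\alpha,\qquad\kappa+7\eps\leqslant\sigma,\qquad\alpha(1-\eps)\geqslant1+\sigma,\qquad p\geqslant2/\sigma.
\end{equation}
Throughout the section $\theta_0$ is smooth and deterministic, $W$ stands for $W^n$, and $\theta$ is the solution on $[0,1]$ from Proposition~\ref{prop:local}(iii). Its velocity is $u=R^\perp\theta$. Constants do not depend on $n$, on $\theta_0$ or on the realization of the noise. For time dependent functions we write $\norm{g}_{\infty,a}=\sup_{t\leqslant1}\norm{g(t)}_a$.

\begin{remark}
The following heuristic compares the construction with a paracontrolled ansatz. Let $J=(\partial_t+\Lambda^\alpha)^{-1}$. An ansatz in the style of \cite{KP22} reads
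\[
\theta=X-\sum_jJ\big(S_ju\cdot\nabla\Delta_jX\big)+\theta^\sharp.
\]
The second term is small compared with the first only at frequencies where $2^{j(\alpha-1)}\gg\abs{u}$, so it is of little use for large solutions. But the two terms are the beginning of the expansion in $u$ of
\[
\sum_j\int_0^tP_{t-r}\Delta_j\big[\text{the $j$-th block of $\xi(r)$, transported by $S_ju$ from time $r$ to time $t$}\big]\,dr.
\]
Transport preserves all $L^p$ norms, so this expression stays bounded however large $u$ is.
\end{remark}

For $j\geqslant0$ let $\Phi^j$ be the flow defined by
\[
\partial_t\Phi^j_t(z)=S_ju(t,\Phi^j_t(z)),\qquad\Phi^j_0(z)=z.
\]
It is adapted, and each $\Phi_t^j$ is a measure preserving diffeomorphism of $\T^2$. The noise seen along this flow is
\begin{equation}\label{eq:N}
N^j_t(z)=\tD_jW_t(\Phi^j_t(z))-\int_0^t\big(S_ju\cdot\nabla\tD_jW_r\big)(\Phi^j_r(z))\,dr.
\end{equation}
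Let $[N^j](z)$ be the $(1/2-\eps)$-H\"older seminorm of $t\mapsto N^j_t(z)$ on $[0,1]$, and set
\[
\calN=\sum_{j\geqslant0}2^{-j(\kappa+\alpha/2+\eps)}\norm[\big]{[N^j]}_{L^{1/\eps}(\T^2)}.
\]
The next lemma is the only probabilistic input of this section.

\begin{lemma}\label{lem:N}
For all $q\geqslant1$ we have $\E[\calN^q]^{1/q}\lesssim\sqrt q$.
\end{lemma}

\begin{proof}
Let $\tilde\varrho_j$ be the symbol of $\tD_j$. By It\^o's product rule,
\[
N^j_t(z)=\sum_{0<\abs{k}\leqslant n}\lambda_k\tilde\varrho_j(k)\int_0^te^{ik\cdot\Phi^j_r(z)}\,d\beta_k(r).
\]
For fixed $z$ this is a continuous real martingale with quadratic variation $t\sum_{0<\abs{k}\leqslant n}\lambda_k^2\tilde\varrho_j(k)^2$. By L\'evy's characterization it is a Brownian motion, and its variance at time $1$ is $\lesssim2^{j(2\kappa+\alpha)}$. So Fernique's theorem gives
\[
\E\big[[N^j](z)^q\big]^{1/q}\lesssim\sqrt q\,2^{j(\kappa+\alpha/2)}
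\]
uniformly in $z$. For $q\geqslant1/\eps$ the claim follows from Minkowski's inequality, and for smaller $q$ from Jensen's inequality.
\end{proof}

From now on we argue for a fixed realization of the noise. We call $g$ an \emph{admissible forcing} if its blocks $\Delta_jg$ are continuous on $[0,1]\times\T^2$ and $\norm{g}_{\infty,2-\sigma}<\infty$.

\begin{definition}\textbf{(Transported ansatz)}\label{def:ansatz}\\
Let $\mu\geqslant1$, let $y_0$ satisfy $\norm{y_0}_3<\infty$, and let $g$ be an admissible forcing. We set $A^j_t=0$ for $t<0$, and
\[
A^j_t(z)=\tD_jy_0(z)+N^j_t(z)+\int_0^t\tD_jg(r,\Phi^j_r(z))\,dr,\qquad t\in[0,1].
\]
For $t\in[0,1]$ and $r<t$, and for $h>0$, let
\[
G^j_{t,r}=(A^j_t-A^j_r)\circ(\Phi^j_t)^{-1},\qquad K^j_h=(\Lambda^\alpha+\mu)e^{-\mu h}P_h\Delta_j.
\]
For a vector field $b$ we then define
\[
Y_j(t)=\int_0^\infty K^j_hG^j_{t,t-h}\,dh,\qquad C_j[b](t)=\int_0^\infty K^j_h\big(b(t)\,G^j_{t,t-h}\big)\,dh,\qquad Y=\sum_{j\geqslant0}Y_j.
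\]
\end{definition}

Let $m_j=2^{j\alpha}+\mu$. By \eqref{eq:kernel}, the kernel of $K^j_h$ satisfies
\begin{equation}\label{eq:K}
\abs{K^j_h(x)}\lesssim m_je^{-cm_jh}\,2^{2j}\wt{x}_j^{-20}.
\end{equation}
We therefore measure the size of $G$ by
\[
\Gamma_j(t)=\sup_x\int_0^\infty\!\!\int_{\R^2}m_je^{-cm_jh}\,2^{2j}\wt{x-y}_j^{-10}\abs{G^j_{t,t-h}(y)}\,dy\,dh,\qquad\size{G}_a=\sup_{j\geqslant0,\,t\leqslant1}2^{ja}\Gamma_j(t).
\]
The functions $Y_j$ and $C_j[b]$ have their Fourier support in the $j$-th annulus, and
\begin{equation}\label{eq:YC}
\norm{Y_j(t)}_{L^\infty}\lesssim\Gamma_j(t),\qquad\norm{C_j[b](t)}_{L^\infty}\lesssim\norm{b(t)}_{L^\infty}\Gamma_j(t).
\end{equation}

\begin{lemma}\label{lem:linear}
We have
\begin{equation}\label{eq:Gamma}
\Gamma_j(t)\lesssim e^{-c\mu t}\norm{\tD_jy_0}_{L^\infty}+\mu^{-\eps}2^{j\sigma}\calN+\mu^{-\eps}2^{-j(1+\sigma)}\sup_{r\leqslant1}\norm{\tD_jg(r)}_{L^\infty},
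\end{equation}
where the term with $\calN$ is absent if $2^j>4n$. Moreover, $Y(0)=y_0$ and
\begin{equation}\label{eq:Y}
(\partial_t+\Lambda^\alpha+\mu)Y=\partial_tW+g-\sum_{j\geqslant0}\dv C_j[S_ju].
\end{equation}
\end{lemma}

\begin{proof}
We estimate the three contributions to $G^j_{t,t-h}$ separately. The contribution of $y_0$ is bounded by $\mathbf 1_{\{h>t\}}\norm{\tD_jy_0}_{L^\infty}$, which gives the first term in \eqref{eq:Gamma}. The contribution of $g$ is bounded by $h\sup_r\norm{\tD_jg(r)}_{L^\infty}$. This gives the third term, because
\[
m_j^{-1}\leqslant\mu^{-\eps}2^{-j\alpha(1-\eps)}\leqslant\mu^{-\eps}2^{-j(1+\sigma)}.
\]
Since $\Phi^j_t$ preserves the measure, the contribution of the noise has $L^{1/\eps}$ norm at most $h^{1/2-\eps}2^{j(\kappa+\alpha/2+\eps)}\calN$. By H\"older's inequality in $y$, it adds at most a constant times
\[
2^{2j\eps}m_j^{-1/2+\eps}2^{j(\kappa+\alpha/2+\eps)}\calN\leqslant\mu^{-\eps}2^{j(\kappa+3\eps+2\alpha\eps)}\calN\leqslant\mu^{-\eps}2^{j\sigma}\calN
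\]
to $\Gamma_j$. It vanishes if $2^j>4n$, because then $\tD_jW=0$. This proves \eqref{eq:Gamma}. In particular $\size{G}_3<\infty$, so the series for $Y$ converges in $C([0,1],C^2)$, and the series in \eqref{eq:Y} converges uniformly.

Next, note that
\[
\int_0^\infty K_h^j\,dh=\Delta_j,\qquad\partial_hK^j_h=-(\Lambda^\alpha+\mu)K^j_h,\qquad\Delta_j\tD_j=\Delta_j.
\]
This gives $Y_j(0)=\Delta_jy_0$. To prove \eqref{eq:Y} we keep $u$ fixed. By \eqref{eq:N}, both sides of the time integrated equation depend continuously on the finite-dimensional path $W$ in the uniform norm. So we may assume that $W$ is $C^1$ in time. For $t>\max\{r,0\}$ we then have
\[
\partial_tG^j_{t,r}=\tD_j(\partial_tW+g)-\dv\big(S_ju\,G^j_{t,r}\big),
\]
and $G^j_{t,r}\to0$ as $r\uparrow t$. Differentiating $Y_j(t)=\int_{-\infty}^tK^j_{t-r}G^j_{t,r}\,dr$ yields
\[
(\partial_t+\Lambda^\alpha+\mu)Y_j=\Delta_j(\partial_tW+g)-\dv C_j[S_ju],
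\]
and we sum over $j$.
\end{proof}

We now choose $g$ so that it accounts for all interactions of $Y$ with itself.

\begin{proposition}\label{prop:fixed}
There are $\delta_0\in(0,1)$ and $M\geqslant1$ such that the following holds. Let $\delta\in(0,\delta_0]$, let $\norm{y_0}_{-\sigma}\leqslant\delta$ and $\norm{y_0}_3<\infty$, and set
\[
\mu=\big(M(1+\calN/\delta)\big)^{1/\eps}.
\]
Then there is an admissible forcing $g$ with
\begin{equation}\label{eq:g}
g=-B(Y,Y)+\sum_{j\geqslant0}\dv C_j[S_jR^\perp Y].
\end{equation}
It satisfies $\size{G}_{-\sigma}\lesssim\delta$, $\size{G}_3<\infty$ and $\norm{Y(1)}_{-\sigma}\leqslant\delta/2$.
\end{proposition}

\begin{proof}
The right hand side of \eqref{eq:g} is a quadratic expression $\mathfrak B(G,G)$. The underlying bilinear map is
\[
\mathfrak B(G,G')=-B(Y,Y')+\sum_j\dv C'_j[S_jR^\perp Y],
\]
where $Y'$ and $C_j'$ are built from $G'$. By \eqref{eq:YC} we have $\norm{Y}_{\infty,a}\lesssim\size{G}_a$ and $\norm{S_jR^\perp Y}_{L^\infty}\lesssim2^{j\sigma}\size{G}_{-\sigma}$. Together with \eqref{eq:B1}, this gives for $a\in\{-\sigma,3\}$
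\begin{equation}\label{eq:frakB}
\norm{\mathfrak B(G,G')}_{\infty,a-1-\sigma}\lesssim\size{G}_{-\sigma}\size{G'}_a+\size{G}_a\size{G'}_{-\sigma}.
\end{equation}

Let $L=1+\norm{y_0}_3+(4n)^{3+\sigma}\calN$, and consider the set of admissible forcings with
\[
\norm{g}_{\infty,-1-2\sigma}\leqslant\delta,\qquad\norm{g}_{\infty,2-\sigma}\leqslant L.
\]
It is complete under the norm $\norm{\cdot}_{\infty,-1-2\sigma}$. Since $\mu^{-\eps}\calN\leqslant\delta/M$, the bound \eqref{eq:Gamma} shows that on this set $\size{G}_{-\sigma}\lesssim\delta$ and $\size{G}_3\lesssim L$. It also shows that two forcings $g,g'$ give $\size{G-G'}_{-\sigma}\lesssim\norm{g-g'}_{\infty,-1-2\sigma}$, because $G$ is affine in $g$. None of these constants depends on $M$. So \eqref{eq:frakB} yields
\begin{gather*}
\norm{\mathfrak B(G,G)}_{\infty,-1-2\sigma}\lesssim\delta^2,\qquad\norm{\mathfrak B(G,G)}_{\infty,2-\sigma}\lesssim\delta L,\\
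\norm{\mathfrak B(G,G)-\mathfrak B(G',G')}_{\infty,-1-2\sigma}\lesssim\delta\norm{g-g'}_{\infty,-1-2\sigma}.
\end{gather*}
For small $\delta_0$ the map $g\mapsto\mathfrak B(G,G)$ is thus a contraction of our set, and it has a fixed point.

Finally, \eqref{eq:Gamma} at $t=1$ gives $\norm{Y(1)}_{-\sigma}\lesssim\delta(e^{-cM}+M^{-1})$. This is at most $\delta/2$ if $M$ is large.
\end{proof}

We come to the a priori bound. The point is that the constants do not depend on the size of $v_0$.

\begin{theorem}\label{thm:apriori}
There are $\delta_0,c,C>0$ such that the following holds. Let $\delta\in(0,\delta_0]$ and $\theta_0=y_0+v_0$, where $\norm{y_0}_{-\sigma}\leqslant\delta$ and $\norm{y_0}_3<\infty$. Then $\theta=Y+v$ on $[0,1]$, where
\[
\norm{Y}_{\infty,-\sigma}\leqslant C\delta,\qquad\norm{Y(1)}_{-\sigma}\leqslant\delta/2,\qquad\norm{Y}_{\infty,3}<\infty,
\]
and
\begin{equation}\label{eq:apriori}
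\norm{v(t)}_{L^p}\leqslant e^{-ct}\norm{v_0}_{L^p}+C\delta(1+\calN/\delta)^{1/\eps},\qquad t\in[0,1].
\end{equation}
\end{theorem}

\begin{proof}
We take $Y$ from Proposition~\ref{prop:fixed}, so only \eqref{eq:apriori} remains to be shown. Let $v=\theta-Y$, $U=R^\perp Y$ and $V=R^\perp v$. Then $v$ has mean zero, $v(0)=v_0$ and $\norm{v}_{\infty,3}<\infty$, which justifies the computations below.

\medskip
\textit{Step 1: The equation for $v$.}\\
Since $u=U+V$, we have
\[
u\cdot\nabla\theta=u\cdot\nabla v+\dv(VY)+B(Y,Y).
\]
We subtract \eqref{eq:Y} from the equation for $\theta$ and insert \eqref{eq:g}. The noise cancels, as do $B(Y,Y)$ and the terms $C_j[S_jU]$, and we are left with
\[
(\partial_t+\Lambda^\alpha+u\cdot\nabla)v=\mu Y-\dv(VY)+\sum_j\dv C_j[S_jV].
\]
We also have $VY=\sum_j(S_jV)Y_j+\sum_j\Delta_jV\sum_{i\leqslant j}Y_i$. Therefore
\begin{equation}\label{eq:v}
(\partial_t+\Lambda^\alpha+u\cdot\nabla)v=\mu Y+\sum_{j\geqslant0}\dv F_j,
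\end{equation}
where
\[
F_j=\big(C_j[S_jV]-(S_jV)Y_j\big)-\Delta_jV\sum_{i\leqslant j}Y_i.
\]
The Fourier support of $F_j$ is contained in $\{\abs{k}\leqslant2^{j+2}\}$.

\medskip
\textit{Step 2: A pointwise bound for $F_j$.}\\
We claim that, at each time and for all $x,x'\in\R^2$,
\begin{equation}\label{eq:F}
\abs{F_j(x)}\lesssim\delta\,2^{j(\sigma-s)}\wt{x-x'}_j^5\,\calG v(x').
\end{equation}
For the second part of $F_j$ this follows from \eqref{eq:G2} and $\sum_{i\leqslant j}\norm{Y_i}_{L^\infty}\lesssim\delta2^{j\sigma}$. The first part is the commutator
\[
\int_0^\infty\!\!\int_{\R^2}K^j_h(x-y)\big(S_jV(t,y)-S_jV(t,x)\big)G^j_{t,t-h}(y)\,dy\,dh.
\]
Note that $V$ is only evaluated at the present time $t$. By \eqref{eq:G2} and the mean value theorem,
\[
\abs{S_jV(y)-S_jV(x)}\lesssim2^{-js}\wt{x-y}_j^6\,\wt{x-x'}_j^5\,\calG v(x').
\]
So by \eqref{eq:K} the commutator is bounded by a constant times $2^{-js}\wt{x-x'}_j^5\,\calG v(x')\,\Gamma_j(t)$. Since $\Gamma_j(t)\lesssim\delta2^{j\sigma}$, this proves \eqref{eq:F}.

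\medskip
\textit{Step 3: Testing the errors against $v^{p-1}$.}\\
Let $\varphi_j=2^{2j}\varphi(2^j\cdot)$, where $\varphi$ is a radial Schwartz function whose Fourier transform equals $1$ on $\{\abs{k}\leqslant4\}$. Then
\[
\langle v^{p-1},\dv F_j\rangle=-\langle\nabla\varphi_j*v^{p-1},F_j\rangle.
\]
We use that $\nabla\varphi_j$ has integral zero, together with the inequality $\abs{a^{p-1}-b^{p-1}}\lesssim\abs{a-b}(\abs{a}^{p-2}+\abs{b}^{p-2})$. This gives
\[
\abs{\langle v^{p-1},\dv F_j\rangle}\lesssim2^j\int_{\T^2}\!\int_{\R^2}2^{2j}\wt{y}_j^{-10}\abs{v(x+y)-v(x)}\big(\abs{v(x)}^{p-2}+\abs{v(x+y)}^{p-2}\big)\abs{F_j(x)}\,dy\,dx.
\]
In the term with $\abs{v(x)}^{p-2}$ we apply \eqref{eq:F} with $x'=x$. In the term with $\abs{v(x+y)}^{p-2}$ we apply it with $x'=x+y$, and we substitute $(x,y)\mapsto(x+y,-y)$. In both terms the weight and $\calG v$ are then evaluated at the same point, and \eqref{eq:G1} yields
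\begin{align}
\abs{\langle v^{p-1},\dv F_j\rangle}&\lesssim\delta\,2^{j(1+\sigma-s)}\int_{\T^2}\abs{v(x)}^{p-2}\calG v(x)\int_{\R^2}2^{2j}\wt{y}_j^{-5}\abs{v(x+y)-v(x)}\,dy\,dx\notag\\
&\lesssim\delta\,2^{j(1+\sigma-2s)}\calD(v).\label{eq:pairF}
\end{align}
This is summable in $j$ by \eqref{eq:param}.

We treat $Y_j=\tD_jY_j$ in the same way, with the kernel of $\tD_j$ in place of $\nabla\varphi_j$ and with the bound $\abs{Y_j}\lesssim\delta2^{j\sigma}$ in place of \eqref{eq:F}. Since $\sigma<1/2<s$, we obtain
\begin{equation}\label{eq:pairY}
\abs{\langle v^{p-1},Y\rangle}\lesssim\delta\sum_j2^{j(\sigma-s)}\int_{\T^2}\abs{v}^{p-2}\calG v\lesssim\delta\norm{v}_{L^p}^{p/2-1}\calD(v)^{1/2}\lesssim\delta\,\calD(v)^{1-1/p},
\end{equation}
where the last step uses Lemma~\ref{lem:D}.

\medskip
\textit{Step 4: Conclusion.}\\
We test \eqref{eq:v} with $v^{p-1}$. The transport term vanishes because $u$ is divergence free. By Lemma~\ref{lem:D}, \eqref{eq:pairF} and \eqref{eq:pairY}, there are $c_1,C_1>0$ such that
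\[
\frac{d}{dt}\norm{v}_{L^p}^p+c_1\calD(v)\leqslant C_1\delta\,\calD(v)+C_1\mu\delta\,\calD(v)^{1-1/p}.
\]
We decrease $\delta_0$ so that $C_1\delta_0\leqslant c_1/2$. Young's inequality and Lemma~\ref{lem:D} then give
\[
\frac{d}{dt}\norm{v}_{L^p}^p\leqslant-cp\norm{v}_{L^p}^p+C(\mu\delta)^p.
\]
Integrating and inserting the value of $\mu$ proves \eqref{eq:apriori}.
\end{proof}

\section{Global existence and uniqueness}\label{sec:global}

We can now state and prove the main theorem.

\begin{theorem}\label{thm:main}
Let $\alpha\in(1,2]$, let the noise satisfy Assumption~\ref{ass}, and let $\kappa<\gamma<\min\{1/2,\alpha-1\}$.
\begin{enumerate}
\item[(i)] For every $\theta_0\in\calC^{-\gamma}$, equation \eqref{eq:sqg} almost surely has a unique solution $\theta\in C([0,\infty),\calC^{-\gamma})$. It is the limit in probability, locally uniformly in time, of the classical solutions with noise $W^n$ and initial condition $S_n\theta_0$.
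\item[(ii)] There are $A,c,C>0$ such that for all $\theta_0\in\calC^{-\gamma}$, $t\geqslant0$ and $q\geqslant1$,
\begin{equation}\label{eq:moments}
\E\Big[\sup_{r\in[t,t+1]}\norm{\theta(r)}_{-\gamma}^q\Big]^{1/q}\leqslant C\big(e^{-ct}\norm{\theta_0}_{-\gamma}^A+q^A\big).
\end{equation}
\item[(iii)] The solution is a Markov process with the Feller property, and it has an invariant probability measure. Every invariant probability measure $\pi$ satisfies $\int\exp(c\norm{f}_{-\gamma}^{1/A})\,\pi(df)<\infty$ for some $c>0$.
\end{enumerate}
\end{theorem}

For the proof we fix $\sigma\in(\gamma,\min\{1/2,\alpha-1\})$ so close to $\gamma$ that $1+2\sigma-\gamma<\alpha$. We take $p$, $\eps$ and $\delta_0$ from Section~\ref{sec:ansatz} and define on $\calC^{-\sigma}$
\[
\calV(f)=\inf\big\{\norm{v}_{L^p}:\ v\text{ smooth with mean zero},\ \norm{f-v}_{-\sigma}<\delta_0\big\}.
\]
This function is finite and upper semicontinuous. By density, the infimum does not change if we allow all mean zero $v\in L^p$. For a suitable $A_0\geqslant1$ we have
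\begin{equation}\label{eq:Vbounds}
\norm{f}_{-\sigma}\lesssim1+\calV(f),\qquad\calV(f)\lesssim1+\norm{f}_{-\gamma}^{A_0}.
\end{equation}
The first bound is Bernstein's inequality. For the second we take $v=S_jf$ with the smallest sufficient $j$, and use $\norm{f-S_jf}_{-\sigma}\lesssim2^{-j(\sigma-\gamma)}\norm{f}_{-\gamma}$ and $\norm{S_jf}_{L^\infty}\lesssim2^{j\gamma}\norm{f}_{-\gamma}$.

\begin{lemma}\label{lem:step}
For every $\theta_0\in\calC^{-\sigma}$, the solution in $\calC^{-\sigma}$ almost surely exists on $[0,1]$. For all $q\geqslant1$ it satisfies
\begin{align}
\E\Big[\sup_{t\leqslant1}\norm{\theta(t)}_{-\sigma}^q\Big]^{1/q}&\leqslant C\calV(\theta_0)+Cq^{1/(2\eps)},\label{eq:step1}\\
\E\big[\calV(\theta(1))^q\big]^{1/q}&\leqslant e^{-c}\calV(\theta_0)+Cq^{1/(2\eps)}.\label{eq:step2}
\end{align}
\end{lemma}

\begin{proof}
Choose a smooth $v_0$ with $\norm{\theta_0-v_0}_{-\sigma}<\delta_0$ and $\norm{v_0}_{L^p}\leqslant\calV(\theta_0)+1$. Let $\theta^n$ be the classical solution with noise $W^n$ and initial condition $S_n\theta_0$. For large $n$, Theorem~\ref{thm:apriori} applies with $\delta=\delta_0$ and $y_0=S_n\theta_0-v_0$. It gives a decomposition $\theta^n=Y^n+v^n$ and a random variable $\calN^n$.

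We pass to a subsequence along which $X^n\to X$ almost surely in $C([0,1],\calC^{-\sigma})$, and we set
\[
H=\liminf_n(1+\calN^n)^{1/\eps}.
\]
Lemma~\ref{lem:N} and Fatou's lemma give $\E[H^q]^{1/q}\lesssim q^{1/(2\eps)}$. By Proposition~\ref{prop:local}(ii), $\theta^n\to\theta$ uniformly on $[0,T]$ for every $T\leqslant1$ with $T<T^*$. Hence
\[
\sup_{t\leqslant T}\norm{\theta(t)}_{-\sigma}\lesssim\norm{v_0}_{L^p}+H
\]
for all such $T$. By Proposition~\ref{prop:local}(i) this forces $T^*>1$, and \eqref{eq:step1} follows.

Since $\norm{Y^n(1)}_{-\sigma}\leqslant\delta_0/2$ and $\theta^n(1)\to\theta(1)$, we have $\norm{\theta(1)-v^n(1)}_{-\sigma}<\delta_0$ for all large $n$. Therefore
\[
\calV(\theta(1))\leqslant\liminf_n\norm{v^n(1)}_{L^p}\leqslant e^{-c}\norm{v_0}_{L^p}+CH,
\]
which proves \eqref{eq:step2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Step 1: Global solutions in $\calC^{-\sigma}$.}\\
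The solution is a measurable function of the initial condition and the noise, and the increments of $W$ after time $k$ are independent of the past. So we can apply Lemma~\ref{lem:step} conditionally at the times $k=1,2,\dots$, and we obtain a global solution in $\calC^{-\sigma}$. By pathwise uniqueness it is a Markov process. Iterating \eqref{eq:step2} with Minkowski's inequality gives
\[
\E\big[\calV(\theta(k))^q\big]^{1/q}\leqslant e^{-ck}\calV(\theta_0)+Cq^{1/(2\eps)}.
\]
Together with \eqref{eq:step1} and \eqref{eq:Vbounds}, this yields
\begin{equation}\label{eq:sigma-moments}
\E\Big[\sup_{t\in[k,k+1]}\norm{\theta(t)}_{-\sigma}^q\Big]^{1/q}\lesssim e^{-ck}\norm{\theta_0}_{-\gamma}^{A_0}+q^{1/(2\eps)}.
\end{equation}

\medskip
\textit{Step 2: Bounds in $\calC^{-\gamma}$.}\\
By \eqref{eq:schauder} and \eqref{eq:B1},
\[
\norm{P_hB(\theta,\theta)}_{-\gamma}\lesssim h^{-(1+2\sigma-\gamma)/\alpha}\norm{\theta}_{-\sigma}^2,
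\]
and this singularity is integrable by the choice of $\sigma$. So \eqref{eq:mild} shows that $\theta\in C([0,\infty),\calC^{-\gamma})$. For $k\geqslant1$ and $t\in[k,k+1]$, the mild formula started at time $k-1$ gives
\[
\norm{\theta(t)}_{-\gamma}\lesssim1+\sup_{r\in[k-1,k+1]}\norm{\theta(r)}_{-\sigma}^2+\norm[\Big]{\int_{k-1}^tP_{t-r}\,dW_r}_{-\gamma}.
\]
For $t\in[0,1]$ we start at time $0$ and get the additional term $\norm{\theta_0}_{-\gamma}$. Now \eqref{eq:moments} follows from \eqref{eq:sigma-moments} and Fernique's theorem. Uniqueness, the convergence of the approximations and the Feller property follow from Proposition~\ref{prop:local}, applied with the exponent $\gamma$.

\medskip
\textit{Step 3: Invariant measures.}\\
We apply \eqref{eq:moments} with $\theta_0=0$ and with an exponent $\gamma'\in(\kappa,\gamma)$. The embedding $\calC^{-\gamma'}\subset\calC^{-\gamma}$ is compact, so the laws of $\theta(t)$, $t\geqslant0$, are tight in $\calC^{-\gamma}$. The Krylov--Bogoliubov theorem gives an invariant measure.

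Let $\pi$ be any invariant probability measure. For $L>0$, invariance and \eqref{eq:moments} give
\[
\int\big(\norm{f}_{-\gamma}^q\wedge L\big)\,\pi(df)\leqslant\int\Big(C^q\big(e^{-ct}\norm{f}_{-\gamma}^A+q^A\big)^q\wedge L\Big)\,\pi(df).
\]
Letting first $t\to\infty$ and then $L\to\infty$, we find $\int\norm{f}_{-\gamma}^q\,d\pi\leqslant(Cq^A)^q$ for all $q\geqslant1$. This implies the stretched exponential bound.
\end{proof}

\begin{remark}
No counterterm is needed. By Proposition~\ref{prop:local}(ii), every regularization of the noise whose stochastic convolutions converge to $X$ in $C([0,T],\calC^{-\gamma})$ leads to the same solution. The exceptional null set in Theorem~\ref{thm:main}(i) may depend on $\theta_0$, because Lemma~\ref{lem:N} uses that the flows are adapted.
\end{remark}

\section{The SQG equation with white noise}\label{sec:white}

In this section we assume in addition that $\inf_k\abs{\lambda_k}>0$, which holds for space-time white noise. We keep the notation of Section~\ref{sec:global}, and we write $Q_t(f,\cdot)$ for the law of $\theta(t)$ when $\theta_0=f\in\calC^{-\sigma}$. Our goal is to check the hypotheses of Harris' theorem.

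\begin{lemma}\label{lem:reach}
For all $R,\eta>0$ there is an integer $k$ such that
\[
\inf_{\calV(f)<R}Q_k\big(f,\{\norm{\cdot}_{-\sigma}\leqslant\eta\}\big)>0.
\]
\end{lemma}

\begin{proof}
Consider first the equation with $W=0$, for which $\calN=0$, and a smooth initial condition $f$ with $\calV(f)<R$. We apply Theorem~\ref{thm:apriori} on the intervals $[k,k+1]$ with $\delta=2^{-k}\delta_0$, each time starting from the decomposition reached at time $k$. This gives
\[
\norm{Y(k)}_{-\sigma}\leqslant2^{-k}\delta_0,\qquad\norm{v(k+1)}_{L^p}\leqslant e^{-c}\norm{v(k)}_{L^p}+C2^{-k}.
\]
So these solutions are bounded by $C(1+R)$ in $\calC^{-\sigma}$ for all times, and their norm at some time $k=k(R,\eta)$ is at most $\eta/2$.

The smooth functions are dense in the open set $\{\calV<R\}$. By Proposition~\ref{prop:local}(ii), there is thus $\eta'>0$ such that $\norm{\theta(k)}_{-\sigma}\leqslant\eta$ whenever $\calV(\theta_0)<R$ and $\sup_{t\leqslant k}\norm{X_t}_{-\sigma}\leqslant\eta'$. The last event has positive probability, because $X$ is a centered Gaussian variable in a separable Banach space.
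\end{proof}

The next lemma uses a shift of the noise, as in the proofs of the strong Feller property in \cite{HM18}.

\begin{lemma}\label{lem:minor}
There are $\eta,c>0$ and a non-zero finite measure $\nu$ on $\calC^{-\sigma}$ such that $Q_1(f,\Gamma)\geqslant c\,\nu(\Gamma)^2$ for all Borel sets $\Gamma$ and all $f$ with $\norm{f}_{-\sigma}\leqslant\eta$.
\end{lemma}

\begin{proof}
Let $\theta^0$ be the solution started from $0$, and let
\[
\tau=1\wedge\inf\{t:\norm{\theta^0(t)}_{-\sigma}\geqslant\eta\},\qquad\Omega_0=\Big\{\sup_{t\leqslant1}\norm{\theta^0(t)}_{-\sigma}<\eta\Big\}.
\]
As in the previous proof, $\Prob(\Omega_0)>0$. We define $\nu(\Gamma)=\Prob(\Omega_0\cap\{\theta^0(1)\in\Gamma\})$.

Fix $a\in(0,\alpha-1-\sigma)$ and set $b=(a+\sigma)/\alpha$, so that $b<1/2$. On $[0,\tau]$ we solve the mild form of
\[
(\partial_t+\Lambda^\alpha)\zeta=-2B(\theta^0,\zeta)-(1-t)B(\zeta,\zeta),\qquad\zeta(0)=f,
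\]
in the norm $\sup_t(\norm{\zeta(t)}_{-\sigma}+t^b\norm{\zeta(t)}_a)$. By \eqref{eq:schauder} and \eqref{eq:B2}, the time integrals that appear are
\[
\int_0^t(t-r)^{-1/\alpha}r^{-b}\,dr\lesssim1,\qquad t^b\int_0^t(t-r)^{-(1+\sigma+a)/\alpha}r^{-b}\,dr\lesssim1.
\]
So for small $\eta$ the Picard iteration converges to an adapted solution of norm $\lesssim\eta$. In particular, $\int_0^\tau\norm{\zeta}_{L^2}^2\,dt$ is bounded by a deterministic constant.

On $[0,\tau]$, the process $\theta^0+(1-t)\zeta$ solves \eqref{eq:sqg} with initial condition $f$ and noise
\[
\widetilde W_t=W_t-\int_0^{t\wedge\tau}\zeta(r)\,dr.
\]
On $\Omega_0$ it equals $\theta^0(1)$ at time $1$. Since $\inf_k\abs{\lambda_k}>0$, the shift is bounded in the Cameron--Martin norm. By Girsanov's theorem there is a density $Z$ such that $\widetilde W$ has the law of $W$ under $Z\,d\Prob$, and $\E[Z^{-1}]\leqslant C$ uniformly in $f$. The Cauchy--Schwarz inequality now gives
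\[
Q_1(f,\Gamma)\geqslant\E\big[Z\,\mathbf 1_{\Omega_0}\mathbf 1_\Gamma(\theta^0(1))\big]\geqslant\frac{\nu(\Gamma)^2}{\E[Z^{-1}]}.\qedhere
\]
\end{proof}

We normalize the total variation distance so that it is at most $1$.

\begin{theorem}\label{thm:mixing}
In the setting of Theorem~\ref{thm:main}, assume that $\inf_k\abs{\lambda_k}>0$. Then there is exactly one invariant probability measure $\pi$, and there are $A,c,C>0$ such that
\[
\norm{Q_t(f,\cdot)-\pi}_{TV}\leqslant Ce^{-ct}\big(1+\norm{f}_{-\gamma}^A\big),\qquad f\in\calC^{-\gamma},\ t\geqslant0.
\]
\end{theorem}

\begin{proof}
We use Harris' theorem in the following form, see \cite{HM11,HMS11}. For $\rho<1$ and $K<\infty$ there is $R=R(\rho,K)$ with the following property. Let $Q$ be a Markov kernel with $Q\calV\leqslant\rho\calV+K$ and
\[
\sup_{\calV(f),\calV(f')<R}\norm{Q(f,\cdot)-Q(f',\cdot)}_{TV}<1.
\]
Then $Q$ has a unique invariant probability measure, and $Q^l(f,\cdot)$ converges to it in total variation, with an error of at most $Ce^{-cl}(1+\calV(f))$.

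By \eqref{eq:step2}, all kernels $Q_k$ with integer $k\geqslant1$ satisfy the first condition with the same $\rho$ and $K$. For the corresponding $R$, Lemmas~\ref{lem:reach} and~\ref{lem:minor} give $k$ and $c'>0$ such that
\[
Q_{k+1}(f,\Gamma)\geqslant c'\nu(\Gamma)^2\qquad\text{whenever }\calV(f)<R.
\]
Let $\bar\nu$ be the total mass of $\nu$. For every $\Gamma$, either $\Gamma$ or its complement has $\nu$-measure at least $\bar\nu/2$. Hence
\[
\abs{Q_{k+1}(f,\Gamma)-Q_{k+1}(f',\Gamma)}\leqslant1-c'\bar\nu^2/4
\]
for all $f,f'\in\{\calV<R\}$, and Harris' theorem applies to $Q_{k+1}$.

The invariant measure from Theorem~\ref{thm:main} is also invariant for $Q_{k+1}$, so it is the unique one. The total variation distance to $\pi$ does not increase in time, and we conclude with \eqref{eq:Vbounds}.
\end{proof}

For space-time white noise we have $\kappa=1-\alpha/2$. This is less than $1/2$ for all $\alpha>1$, and it is less than $\alpha-1$ exactly if $\alpha>4/3$. We have therefore shown the following.

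\begin{corollary}\label{cor:white}
Let $\alpha\in(4/3,2]$, let $\xi$ be a non-zero multiple of mean zero space-time white noise on $\T^2$, and let $1-\alpha/2<\gamma<\min\{1/2,\alpha-1\}$. Then the SQG equation \eqref{eq:sqg} is globally well posed in $\calC^{-\gamma}$. It has a unique invariant probability measure, this measure has stretched exponential tails, and the law of every solution converges to it exponentially fast in total variation.
\end{corollary}

\begin{remark}
With white noise, the drift $u$ leaves the Young regime of \cite{KP22} when $\alpha\leqslant3/2$. It falls below their threshold $(2-2\alpha)/3$ when $\alpha\leqslant10/7$. We need no enhancement of the drift because of two cancellations: the resonant product of $Y$ with its own velocity is covered by Lemma~\ref{lem:B}, and the term $u\cdot\nabla v$ drops out of the $L^p$ estimate.
\end{remark}

\begin{remark}
Two cases are not covered here. The first is white noise with $\alpha\leqslant4/3$, where the equation is critical or supercritical. The second is $\alpha>3/2$ with a noise so much rougher than white that $1/2\leqslant\kappa<\alpha-1$. Then the equation is still subcritical, but Lemma~\ref{lem:B} is not available, and the resonant part of $B(Y,Y)$ would have to be constructed by probabilistic arguments.
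\end{remark}

\appendix
\section{Appendix}

\subsection{The commutator estimate for the nonlinearity}\label{app:B}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
Write $f_i=\Delta_if$ and $g_l=\Delta_lg$. By symmetry it suffices to consider $\Delta_jB(f_i,g_l)$ for $l\leqslant i$. Looking at the Fourier supports, we see that this term vanishes except in two cases.

If $\abs{i-j}\leqslant2$, then \eqref{eq:kernel} gives
\begin{equation}\label{eq:para}
\norm{\Delta_jB(f_i,g_l)}_{L^\infty}\lesssim2^j\norm{f_i}_{L^\infty}\norm{g_l}_{L^\infty}.
\end{equation}

In the other case $i>j+2$ and $i-l\leqslant2$. Let $K$ be the kernel of $R^\perp\sum_{\abs{i'-i}\leqslant3}\Delta_{i'}$. It is odd, it acts as $R^\perp$ on both $f_i$ and $g_l$, and $\int\abs{y}\abs{K(y)}\,dy\lesssim2^{-i}$. If $\phi$ denotes the kernel of $\Delta_j$, then the oddness of $K$ gives
\[
2\Delta_jB(f_i,g_l)(x)=\iint K(y-z)\cdot\big(\nabla\phi(x-y)-\nabla\phi(x-z)\big)f_i(y)g_l(z)\,dy\,dz.
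\]
Since $\norm{\nabla^2\phi}_{L^1}\lesssim2^{2j}$, we obtain
\begin{equation}\label{eq:reso}
\norm{\Delta_jB(f_i,g_l)}_{L^\infty}\lesssim2^{2j-i}\norm{f_i}_{L^\infty}\norm{g_l}_{L^\infty}.
\end{equation}

For \eqref{eq:B1}, we estimate the block of higher frequency with $\norm{\cdot}_a$ and the other one with $\norm{\cdot}_{-\sigma}$. The terms \eqref{eq:para} then sum to a multiple of $2^{j(1+\sigma-a)}$, because $\sigma>0$. The terms \eqref{eq:reso} give
\[
2^{2j}\sum_{i>j}2^{i(\sigma-a-1)}\lesssim2^{j(1+\sigma-a)},
\]
because $\sigma-a\leqslant2\sigma<1$.

For \eqref{eq:B2} we use $\sum_l\norm{g_l}_{L^\infty}\lesssim\norm{g}_a$ and $\sum_{i\leqslant j+2}\norm{f_i}_{L^\infty}\lesssim2^{j\sigma}\norm{f}_{-\sigma}$. Then \eqref{eq:para} and \eqref{eq:reso}, together with their versions with $f$ and $g$ exchanged, sum to a multiple of $2^{j(1+\sigma)}\norm{f}_{-\sigma}\norm{g}_a$.
\end{proof}

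\subsection{The dissipation in \texorpdfstring{$L^p$}{Lp}}\label{app:D}

\begin{proof}[Proof of Lemma~\ref{lem:D}]
Let $\psi(a)=\abs{a}^{p/2-1}a$ and $w=\psi(v)$. For real numbers $a,b$ we have
\begin{equation}\label{eq:elem}
(\abs{a}+\abs{b})^{p-2}(a-b)^2\simeq(\psi(a)-\psi(b))^2\simeq(a^{p-1}-b^{p-1})(a-b).
\end{equation}
By the first relation, the symmetry between $x$ and $x+y$, and Parseval's identity,
\[
\calD(v)\simeq\int_{\T^2}\!\int_{\R^2}\frac{\abs{w(x+y)-w(x)}^2}{\abs{y}^{2+2s}}\,dy\,dx\simeq\norm{\Lambda^sw}_{L^2}^2\leqslant\norm{\Lambda^{\alpha/2}w}_{L^2}^2.
\]
For $\alpha<2$, the representation of $\Lambda^\alpha$ by its L\'evy measure and the second relation in \eqref{eq:elem} give $\norm{\Lambda^{\alpha/2}w}_{L^2}^2\simeq\langle v^{p-1},\Lambda^\alpha v\rangle$. For $\alpha=2$ both of these quantities are multiples of $\int v^{p-2}\abs{\nabla v}^2$. This proves the upper bound for $\calD(v)$.

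For the lower bound we use that $v$ has mean zero. Jensen's inequality gives
\[
\norm{v}_{L^p}^p\lesssim\int_{\T^2}\!\int_{[-\pi,\pi]^2}\abs{v(x+y)-v(x)}^p\,dy\,dx.
\]
Since $\abs{a-b}^p\leqslant(\abs{a}+\abs{b})^{p-2}(a-b)^2$, the right hand side is $\lesssim\calD(v)$.
\end{proof}

\end{document}
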